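\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title[Pyber's theorem for approximate groups]{Pyber's theorem for approximate groups and quasi-polynomial bounds in the Breuillard--Green--Tao theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

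\begin{document}

\begin{abstract}
Pyber proved that a group of order $n$ has an abelian subgroup of order $\exp(\Omega(\sqrt{\log n}))$, which is best possible. We extend this bound to approximate subgroups of arbitrary groups: if $A$ is a finite symmetric set with $|A^3|\leq K|A|$, then $A^2$ contains at least $\exp(c\sqrt{\log|A|}-C\log^22K)$ pairwise commuting elements. This proves a conjecture of Schildkraut, who obtained the exponents $1/6$ and $1/8$ in place of $1/2$ under restrictions on the ambient group.

The main step is an effective form of the Breuillard--Green--Tao theorem: every $K$-approximate group is covered by $\exp(O(\log^42K))$ cosets of a finite-by-nilpotent group. We give applications to Ramsey Cayley graphs, to progression-free sets, and to groups of slightly superpolynomial growth.
\end{abstract}

\maketitle

\section{Introduction}

A large abelian subgroup lets one bring the tools of additive combinatorics to bear on a non-abelian problem. For finite groups, the size of the abelian subgroup one can count on is known.

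\begin{theorem}[Pyber \cite{Pyber}]\label{thm:pyber}
Every finite group $G$ has an abelian subgroup of order at least $\exp(c\sqrt{\log|G|})$, where $c>0$ is an absolute constant.
\end{theorem}

The $p$-groups constructed by Ol'shanskii \cite{Olshanskii} show that only the value of $c$ can be improved.

Schildkraut \cite{Sch} recently studied the same question for a finite symmetric subset $A$ of a group $G$ satisfying $|A^3|\leq K|A|$. Call a set \emph{commuting} if its elements commute pairwise. For solvable $G$, he found a commuting subset of $A^4$ of size $\exp(c\log^{1/6}|A|/\log2K)$. For finite $G$ with no alternating subquotient of degree $d$, he found one of size $\exp(c_d\log^{1/8}|A|/\log2K)$. He conjectured that no hypothesis on $G$ is needed.

\begin{conjecture}[{\cite[Conjecture~12.1]{Sch}}]\label{conj:sch}
There is an absolute constant $\alpha>0$ such that, if $A$ is a finite symmetric subset of any group and $|A^3|\leq K|A|$, then $A^4$ has a commuting subset of size $\exp(\Omega(\log^\alpha|A|/\log2K))$.
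\end{conjecture}

Our main result removes all hypotheses on $G$ and attains Pyber's exponent.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $G$ be any group, and let $A\subset G$ be a finite symmetric set with $|A^3|\leq K|A|$. Then there is a commuting set $T\subset A^2$ with
\[|T|\geq\exp\left(c\sqrt{\log|A|}-C\log^22K\right).\]
In particular, Conjecture~\ref{conj:sch} holds with $\alpha=1/4$.
\end{theorem}

When $\log2K$ is at most a small multiple of $\log^{1/4}|A|$, this bound is $\exp(\Omega(\sqrt{\log|A|}))$, and so is optimal up to the implied constant. For comparison, the bounds of \cite{Sch} exceed a constant only when $\log2K=O(\log^{1/6}|A|)$. For solvable groups we also obtain the optimal exponent in the exact form of \cite[Theorem~1.2]{Sch}, for all $K$.

\begin{theorem}\label{thm:solvable}
There is an absolute constant $c>0$ with the following property. Let $G$ be a solvable group, and let $A\subset G$ be a finite symmetric set with $|A^3|\leq K|A|$. Then there is a commuting set $T\subset A^4$ with
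\[|T|\geq\exp\left(c\frac{\sqrt{\log|A|}}{\log2K}\right).\]
\end{theorem}

We have not been able to reach $\alpha=1/2$ in Conjecture~\ref{conj:sch} for general groups; see Section~\ref{sec:conclusion}.

\subsection{The structure of approximate groups}

Building on work of Hrushovski \cite{Hrushovski}, Breuillard, Green, and Tao \cite{BGT} proved that every $K$-approximate group is covered by $O_K(1)$ cosets of a finite-by-nilpotent group. Their proof uses ultraproducts and the solution of Hilbert's fifth problem, and gives no bound on the number of cosets. Effective bounds are known for residually nilpotent groups \cite{Tointon} and for linear groups of bounded dimension \cite{EMPS}, among other classes, but to our knowledge none has been known in general. On the way to Theorem~\ref{thm:main} we prove a quasi-polynomial bound.

\begin{theorem}\label{thm:structure}
Let $A$ be a finite symmetric subset of any group, with $1\in A$ and $|A^3|\leq K|A|$. Then there are subgroups $H\unlhd\Gamma\leq\langle A\rangle$ such that $H\subset A^4$, the quotient $\Gamma/H$ is nilpotent, and $A$ is covered by $\exp(O(\log^42K))$ left cosets of $\Gamma$.
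\end{theorem}

An example of Eberhard shows that $K^{\Omega(\log\log K)}$ cosets may be needed (see \cite[Section~3.1]{EMPS}), so no polynomial bound is possible. The theorem of \cite{BGT} also controls the rank and step of $\Gamma/H$, which we do not address. Theorem~\ref{thm:structure} is independent of the classification of finite simple groups, which enters this paper only through Theorem~\ref{thm:pyber}.

\subsection{Application: Groups of slow growth}

Shalom and Tao \cite{ST} showed that Gromov's theorem on groups of polynomial growth remains true for growth $n^{c(\log\log n)^c}$. Theorem~\ref{thm:structure} removes a logarithm from the exponent.

\begin{corollary}\label{cor:growth}
There are absolute constants $c,n_0>0$ with the following property. Let $S$ be a finite symmetric generating set of a group $G$, with $1\in S$. If $|S^n|\leq n^{c\log^{1/4}n}|S|$ for some $n\geq n_0$, then $G$ is virtually nilpotent.
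\end{corollary}

\subsection{Application: Ramsey Cayley graphs and progression-free sets}

A graph on $N$ vertices is \emph{$C$-Ramsey} if its cliques and independent sets have size at most $C\log_2N$. Alon conjectured that, for some $C$, all finite groups have $C$-Ramsey Cayley graphs. Extending work of Conlon, Fox, Pham, and Yepremyan \cite{CFPY}, Schildkraut \cite[Theorem~1.6]{Sch} proved this for groups whose order $N$ has no divisor $2^a3^b$ exceeding $\exp(\exp((\log\log\log N)^{1/3}))$. Using Theorem~\ref{thm:main} in his argument widens the range.

\begin{corollary}\label{cor:ramsey}
There is an absolute constant $c>0$ such that, if $N$ is sufficiently large and has no divisor $2^a3^b$ exceeding $\exp(c\sqrt{\log\log N})$, then every group of order $N$ has a $24000$-Ramsey Cayley graph.
\end{corollary}

In the same way, the translational case of the local Roth theorem \cite[Theorem~1.10]{Sch} extends to all groups, and its exponent improves from $1/1305$ to $1/288$.

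\begin{corollary}\label{cor:roth}
Let $A$ be a sufficiently large finite subset of any group, and suppose that $x,xy,xy^2\in A$ implies $y=1$. Then $|AA^{-1}|\geq|A|\exp(\Omega(\log^{1/288}|A|))$.
\end{corollary}

\subsection{Organization}

Section~\ref{sec:prelim} collects notation and standard facts. In Section~\ref{sec:approach} we state our key result, Proposition~\ref{prop:norm}, and deduce Theorems~\ref{thm:main} and~\ref{thm:structure} from it. The proposition is proved in Sections~\ref{sec:measure} and~\ref{sec:commutator}. We prove Theorem~\ref{thm:solvable} in Section~\ref{sec:solvable} and the three corollaries in Section~\ref{sec:applications}. Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groups}

We write $[g,h]:=g^{-1}h^{-1}gh$, and we write $Z(G)$ for the center and $C_G(g)$ for a centralizer. Note that $[g,x]=[g,y]$ if and only if $xy^{-1}$ commutes with $g$. A \emph{pseudonorm} on $G$ is a function $\nu\colon G\to[0,\infty)$ with $\nu(1)=0$, $\nu(g^{-1})=\nu(g)$, and $\nu(gh)\leq\nu(g)+\nu(h)$.

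A \emph{chain} of length $m$ is a sequence $g_1,\ldots,g_m$ of pairwise commuting elements with $g_i\notin\langle g_1,\ldots,g_{i-1}\rangle$ for each $i$. The $2^m$ subset products of a chain are distinct. Our chains all arise from \emph{centralizer descents}: starting from a subgroup $Q_0$, we repeatedly choose $g_{i+1}\in Q_i\setminus Z(Q_i)$ and set $Q_{i+1}:=C_{Q_i}(g_{i+1})$. The elements chosen form a chain, since $g_1,\ldots,g_i\in Z(Q_i)$.

We need one standard group-theoretic fact.

\begin{lemma}\label{lem:supplement}
Let $\Gamma$ be a finitely generated group with a finite normal subgroup $H$ such that $\Gamma/H$ is nilpotent. Then $\Gamma$ has a nilpotent subgroup of index at most $|H|$.
\end{lemma}
\begin{proof}
The centralizer of $H$ has finite index in $\Gamma$, and it is nilpotent, being a central extension of a subgroup of $\Gamma/H$. Finitely generated nilpotent groups are residually finite, so $\Gamma$ has a normal subgroup $N$ of finite index with $N\cap H=\{1\}$. Use bars for images modulo $N$, and let $\overline P$ be a minimal subgroup with $\overline P\,\overline H=\overline\Gamma$. By minimality, $\overline P\cap\overline H$ lies in every maximal subgroup of $\overline P$. Thus the finite group $\overline P$ is nilpotent modulo its Frattini subgroup, and so is nilpotent. Its preimage in $\Gamma$ has index at most $|H|$ and embeds in $\overline P\times\Gamma/H$.
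\end{proof}

\subsection{Sets with small tripling}

All finite sets in our hypotheses are nonempty. A set $A$ is \emph{symmetric} if $A=A^{-1}$, and \emph{centered} if also $1\in A$.

\begin{lemma}[{see \cite[Lemmas~4.1 and~4.3]{EMPS}}]\label{lem:tripling}
Let $A\subset G$ be finite and symmetric with $|A^3|\leq K|A|$. Then $|A^n|\leq K^{n-1}|A|$ for $n\geq1$. Moreover, $|A^n\cap Q|\leq K^{n-1}|A^2\cap Q|$ for every subgroup $Q\leq G$ and every $n\geq2$.
\end{lemma}

\subsection{Entropy}

For probability measures $\mu,\mu'$ on a countable set, write $\HH(\mu):=-\sum\mu\log\mu$ and $\DD(\mu\|\mu'):=\sum\mu\log(\mu/\mu')$. The divergence $\DD$ is nonnegative, is lower semicontinuous in $\mu$, and obeys the chain rule. We also use the standard inequalities
\begin{align}
\|\sqrt\mu-\sqrt{\mu'}\|_2^2&\leq\DD(\mu\|\mu'),\label{eq:hellinger}\\
\mu(F)\log\frac1{\mu'(F)}&\leq\DD(\mu\|\mu')+\log2\qquad\text{for every event }F.\label{eq:fano}
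\end{align}

\subsection{Asymptotic notation}

Logarithms are natural. The statements $f=O(g)$, $f\lesssim g$, and $g=\Omega(f)$ all mean that $|f|\leq Cg$ for an absolute constant $C$. Throughout, we write
\[\lambda:=\log2K.\]

\section{Our approach}\label{sec:approach}

Theorems~\ref{thm:main} and~\ref{thm:structure} follow from the existence of a pseudonorm which has large balls and contracts under commutators.

\begin{proposition}\label{prop:norm}
Let $A$ be a finite centered set with $|A^3|\leq K|A|$. There is a pseudonorm $\nu$ on $\langle A\rangle$ whose balls $B_\eps:=\{g:\nu(g)\leq\eps\}$ have the following properties.
\begin{enumerate}[(1)]
\item For every $n\geq1$, we have $B_1^n\subset A^{4+\lfloor n/(10\lambda)\rfloor}$. In particular, $B_1\subset A^4$.
\item For all $g,h\in B_1$, we have $\nu([g,h])\leq\frac12\nu(g)\nu(h)$.
\item For $0<\eps\leq1/2$, the set $A$ is covered by $\eps^{-O(\lambda^4)}$ left translates of $B_\eps$.
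\end{enumerate}
\end{proposition}

\subsection{Strategy}

We replace $A$ by a probability measure $p$ which maximizes entropy minus a multiple of the mean word distance between two independent samples. The maximizer satisfies a nonlinear equation, and so does every translate $gp$. We use this equation twice.

First, it shows that $gp$ can be recovered accurately from a few samples. This bounds the number of essentially different translates $gp$ with $g\in A$.

Second, the linearization of the equation is an operator of Hilbert--Schmidt norm $O(\lambda)$, so it has only $O(\lambda^2)$ eigenvalues near $1$. The corresponding eigenvectors span a space which serves as a tangent space to the orbit of $p$. We measure a group element by how far it moves $p$ (its \emph{translation part}) and how far it moves this space (its \emph{rotation part}). These two quantities obey commutator estimates like those for Euclidean isometries.

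\subsection{Connections to prior work}

Estimates like Proposition~\ref{prop:norm}(2) go back to the proofs of Jordan's theorem by Bieberbach and Frobenius and to Gleason's work on Hilbert's fifth problem (see \cite{TaoBook}). In \cite{BGT}, such an estimate is proved for an escape norm after passing to a Lie model. The separation into rotation and translation parts is familiar from Gromov's theorem on almost flat manifolds \cite{BK}. Extracting a finite-dimensional space from an equation on the group is in the spirit of Kleiner \cite{Kleiner}, although our equation is nonlinear, of the mean-field type studied in statistical mechanics, and we treat it by a form of Lyapunov--Schmidt reduction.

Our sampling step is related to the method of Croot and Sisask \cite{CS}, and it converts a prediction bound into a packing bound as in Yang and Barron \cite{YB}. Finally, the idea of building a commuting set by choosing each new element as deep as possible in a normal series, and then counting subset products, is taken from \cite{Sch}.

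\subsection{Proofs of Theorems~\ref{thm:structure} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:structure} assuming Proposition~\ref{prop:norm}]
Let $\Gamma:=\langle B_1\rangle$ and $H:=B_0$. Then $H$ is a subgroup contained in $A^4$. For $h\in H$ and $g\in B_1$, property (2) gives $g^{-1}hg=h[h,g]\in H$, so $H\unlhd\Gamma$. Also by (2), every left-normed commutator of $k$ elements of $B_1$ lies in $B_{2^{1-k}}$. Since $B_1$ is finite, this ball equals $H$ for large $k$. These commutators normally generate the $k$th term of the lower central series of $\Gamma$, so $\Gamma/H$ is nilpotent. Property (3) with $\eps=1/2$ gives the covering.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:norm}]
Suppose first that $A$ is centered, and let $M$ be the largest size of a commuting subset of $A^4$. We will show that
\begin{equation}\label{eq:main}
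\log|A|\lesssim\lambda^4+\log^2M.
\end{equation}
Let $H$ and $\Gamma$ be as in the previous proof. Since $H\subset A^4$, Theorem~\ref{thm:pyber} gives $\log|H|\lesssim\log^2M$. By Lemma~\ref{lem:supplement}, there is a nilpotent subgroup $P_0\leq\Gamma$ of index at most $|H|$. Let $Y_0$ be the largest intersection of $B_{1/2}$ with a right coset of $P_0$. Then
\begin{equation}\label{eq:Y0}
|Y_0|\geq e^{-O(\lambda^4)}|A|/|H|\qquad\text{and}\qquad Y_0Y_0^{-1}\subset B_1\cap P_0.
\end{equation}

Let $P_0=\gamma_1\geq\gamma_2\geq\cdots$ be the lower central series. We perform a centralizer descent from $P_0$, maintaining a set $Y_i$ with $Y_iY_i^{-1}\subset B_1\cap P_i$. Stop if $B_1\cap P_i\subset Z(P_i)$. Otherwise, take $j$ maximal with $B_1\cap P_i\cap\gamma_j\not\subset Z(P_i)$, choose $g_{i+1}$ in this set but outside $Z(P_i)$, and put $P_{i+1}:=C_{P_i}(g_{i+1})$. The ball $B_1$ is closed under commutators by (2), so every $x\in B_1\cap P_i$ satisfies
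\[[g_{i+1},x]\in B_1\cap P_i\cap\gamma_{j+1}\subset B_1\cap Z(P_i).\]
The last set has at most $M$ elements. Hence $B_1\cap P_i$ meets at most $M$ right cosets of $P_{i+1}$. So does $Y_i$, which lies in a right translate of $B_1\cap P_i$. Let $Y_{i+1}$ be the largest intersection of $Y_i$ with such a coset. Then $|Y_{i+1}|\geq|Y_i|/M$ and $Y_{i+1}Y_{i+1}^{-1}\subset B_1\cap P_{i+1}$.

After $m$ steps, the abelian group $V:=\langle g_1,\ldots,g_m\rangle$ satisfies, by (1) and Lemma~\ref{lem:tripling},
\[2^m\leq|B_1^m\cap V|\leq K^{3+m/(10\lambda)}|A^2\cap V|\leq K^3e^{m/10}M.\]
The descent therefore stops after $m\leq2\log(K^3M)$ steps. At that point $|Y_m|\leq|B_1\cap Z(P_m)|\leq M$, so $\log|Y_0|\leq(m+1)\log M\lesssim\lambda^2+\log^2M$. Together with \eqref{eq:Y0}, this proves \eqref{eq:main}.

By \eqref{eq:main}, we have $\log M\geq c\sqrt{\log|A|}-\lambda^2$. By Lemma~\ref{lem:tripling}, some abelian subgroup meets $A^2$ in at least $M/K^3$ elements, which gives the stated bound.

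If $1\notin A$, apply this to $A_1:=A\cup\{1\}$. We have $A_1^3=A^3\cup A^2$, so $|A_1^3|\leq2K|A_1|$, and every subgroup $V$ satisfies $|A_1^2\cap V|\leq|A^2\cap V|+|A\cap V|\leq2|A^2\cap V|$. Only the constant $C$ changes.

For the last assertion, assume $|A|\geq2$ and put $u:=\log^{1/4}|A|/\lambda$. We have found $T\subset A^2\subset A^4$ with $\log|T|\geq\lambda^2(cu^2-C)$, which is $\Omega(u)$ once $u$ exceeds an absolute constant. For bounded $u$, any pair $\{1,x\}\subset A^2$ suffices.
\end{proof}

\section{An extremal measure}\label{sec:measure}

In this section and the next, $A$ is as in Proposition~\ref{prop:norm}, $G=\langle A\rangle$, and
\[\beta:=100\lambda.\]
Let $|x|$ be the least $n\geq0$ with $x\in A^n$, and let $d(x,y):=|x^{-1}y|$ be the left-invariant word metric. The group acts on functions by $(gf)(x):=f(g^{-1}x)$. The tripling hypothesis is used only through the following consequence of Lemma~\ref{lem:tripling}:
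\begin{equation}\label{eq:partition}
\sum_{x\in G}e^{-\lambda|x|}\leq1+\sum_{n\geq1}\frac{K^{n-1}|A|}{(2K)^n}\leq2|A|.
\end{equation}

\subsection{The variational problem}

For a probability measure $q$ on $G$ with $\sum_xq(x)|x|<\infty$, define
\[U_q(x):=\sum_yd(x,y)q(y),\qquad\cE(q):=\sum_xq(x)U_q(x),\qquad\Phi(q):=\HH(q)-\frac\beta2\cE(q).\]
Note that $U_{gq}=gU_q$ and $\Phi(gq)=\Phi(q)$. The triangle inequality gives
\begin{equation}\label{eq:triangle}
\big|d(x,y)-|x|\big|\leq|y|,\qquad\text{and so}\qquad\big|U_q(x)-|x|\big|\leq U_q(1).
\end{equation}

\begin{lemma}\label{lem:measure}
There is a probability measure $p$ on $G$ such that, with $U:=U_p$,
\begin{enumerate}[(1)]
\item $\big|U(x)-|x|\big|\leq2.1$ for all $x\in G$;
\item $p=e^{-\beta U}/Z$, where $Z:=\sum_xe^{-\beta U(x)}$; and
\item $\sum_xp(x)e^{2|x|}\lesssim1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:triangle} and the finiteness of balls, $U_q$ attains its minimum. After translating $q$ we may assume that it does so at $1$; call such a measure \emph{normalized}. It satisfies $\sum_xq(x)|x|=U_q(1)\leq\cE(q)$. Its divergence from the measure proportional to $e^{-\lambda|x|}$ is nonnegative, so \eqref{eq:partition} gives
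\[\HH(q)\leq\lambda\cE(q)+\log2|A|.\]
In particular, $\Phi$ is bounded above. The uniform measure on $A$ has $\Phi\geq\log|A|-\beta$, and every normalized $q$ with $\Phi(q)\geq\log|A|-\beta$ satisfies
\begin{equation}\label{eq:moment}
U_q(1)\leq\cE(q)\leq\frac{\beta+\log2}{\beta/2-\lambda}\leq\frac{101}{49}<2.1.
\end{equation}

Take a maximizing sequence of such measures. It is tight by \eqref{eq:moment}, so a subsequence converges in $\ell^1$ to a probability measure $p$ with finite first moment. Let $\pi$ be the probability measure $e^{-\beta|x|}/Z_0$, and put $(x|y):=\frac12(|x|+|y|-d(x,y))$. Then
\[\Phi(q)=\log Z_0-\DD(q\|\pi)+\beta\sum_{x,y}q(x)q(y)(x|y).\]
Since $0\leq(x|y)\leq\min(|x|,|y|)$, the second moment of $(x|y)$ under $q\otimes q$ is at most $U_q(1)^2$. By uniform integrability, the last sum converges along our subsequence to its value at $p$. As $\DD$ is lower semicontinuous, $p$ maximizes $\Phi$. Normalize $p$. Then (1) follows from \eqref{eq:triangle} and \eqref{eq:moment}.

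By (1) and \eqref{eq:partition}, $p':=e^{-\beta U}/Z$ is a probability measure with finite first moment. By concavity of entropy, as $s\to0^+$ we have
\begin{align*}
0&\geq\Phi((1-s)p+sp')-\Phi(p)\\
&\geq s\Big(\HH(p')-\HH(p)-\beta\sum_x(p'(x)-p(x))U(x)\Big)-o(s)=s\,\DD(p\|p')-o(s).
\end{align*}
Thus $p=p'$, which is (2).

Finally, (1) gives $Z\geq|A|e^{-3.1\beta}$, so $p(x)\leq e^{-\beta(|x|-5.2)}/|A|$. For $|x|\geq6$ we have $\beta(|x|-5.2)\geq10\lambda|x|\geq(\lambda+2)|x|$. By \eqref{eq:partition}, the sum in (3) is at most $e^{10}+2$.
\end{proof}

Fix this $p$, and let $v:=\sqrt p$, an everywhere positive unit vector in $\ell^2(G)$. Define two pseudonorms on $G$ by
\[t(g):=\|gv-v\|_2,\qquad\delta(g):=\|gU-U\|_\infty.\]
The first is the translation part of $g$. The second relates it to word length.

\begin{lemma}\label{lem:compare}
For every $g\in G$ we have $\big|\delta(g)-|g|\big|\leq4.2$. If $t(g)\leq1/2$, then $\delta(g)\lesssim t(g)$.
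\end{lemma}
\begin{proof}
By Lemma~\ref{lem:measure}(1), $gU-U$ is within $4.2$ of the function $x\mapsto|g^{-1}x|-|x|$, whose supremum norm is $|g|$. This gives the first claim. Next, $gU-U=\sum_yd(\cdot,y)(gp-p)(y)$, and $gp-p$ has total mass zero. By \eqref{eq:triangle}, the Cauchy--Schwarz inequality, and Lemma~\ref{lem:measure}(3),
\[\delta(g)\leq\sum_y|y|\cdot|gv(y)-v(y)|\cdot(gv(y)+v(y))\leq t(g)\big(|g|+O(1)\big)\leq t(g)\big(\delta(g)+O(1)\big).\]
The second claim follows on rearranging.
\end{proof}

\subsection{Counting translates}

\begin{lemma}\label{lem:cover}
For $0<\eps\leq1/2$, the set $A$ is covered by $(\beta/\eps)^{O(\beta^2)}$ left translates of $\{g:t(g)\leq\eps\}$.
\end{lemma}
\begin{proof}
Given $\xi_1,\ldots,\xi_k\in G$, define a probability measure $q_k$ on $G$ by $q_k:=p$ if $k<\beta$, and by
\[q_k(x):=\frac1{Z_k}\exp\Big(-\frac\beta k\sum_{i=1}^kd(x,\xi_i)\Big)\]
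if $k\geq\beta$. The normalizing constant $Z_k$ is finite by \eqref{eq:partition}. Let $g\in A$, and let the $\xi_i$ be independent samples from $gp$. We claim that
\begin{equation}\label{eq:predict}
\EE\,\DD(gp\|q_k)\lesssim\frac{\beta^2}{\max(k,\beta)}.
\end{equation}
For $k<\beta$, we have $\DD(gp\|p)\leq\beta\delta(g)\leq5.2\beta$. For $k\geq\beta$, the construction of $q_k$ commutes with left translation, so we may assume $g=1$. Put $W_{x,i}:=d(x,\xi_i)-U(x)$, which has mean zero. By Lemma~\ref{lem:measure}(2),
\[\DD(p\|q_k)=\log\frac{Z_k}Z+\frac\beta k\sum_{i=1}^k\sum_xp(x)W_{x,i}.\]
Jensen's inequality and independence now give
\[\EE\,\DD(p\|q_k)\leq\log\frac{\EE Z_k}Z=\log\sum_xp(x)\left(\EE e^{-(\beta/k)W_{x,1}}\right)^k.\]
We have $|W_{x,1}|\leq|\xi_1|+2.1$ and $\beta/k\leq1$. The inequality $e^u\leq1+u+u^2e^{|u|}$ and Lemma~\ref{lem:measure}(3) show that the inner expectation is at most $1+O(\beta^2/k^2)$, uniformly in $x$. This proves \eqref{eq:predict}.

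Let $n:=\lceil C\beta^2/\eps^2\rceil$ for a large absolute constant $C$. On $G^n$, consider the probability measures $P_g:=(gp)^{\otimes n}$ and
\[Q(\xi_1,\ldots,\xi_n):=\prod_{k=0}^{n-1}q_k(\xi_{k+1}).\]
Note that $Q$ does not depend on $g$. For $g\in A$, the chain rule and \eqref{eq:predict} give $\DD(P_g\|Q)\lesssim\beta^2\log n$. By \eqref{eq:hellinger}, \eqref{eq:predict}, and Markov's inequality, the event
\[F_g:=\{\|gv-\sqrt{q_n}\|_2\leq\eps/2\}\subset G^n\]
has $P_g(F_g)\geq1/2$. So \eqref{eq:fano} gives $Q(F_g)\geq n^{-O(\beta^2)}$.

Take a maximal set $X\subset A$ such that $t(g^{-1}g')=\|g'v-gv\|_2>\eps$ for all distinct $g,g'\in X$. The events $F_g$ for $g\in X$ are disjoint, so $|X|\leq n^{O(\beta^2)}$. By maximality, $A\subset X\cdot\{g:t(g)\leq\eps\}$.
\end{proof}

\section{The commutator estimate}\label{sec:commutator}

In this section $G$ acts unitarily on the complex space $\ell^2(G)$, and $\|\cdot\|$ without a subscript is the operator norm.

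\subsection{Linearization}

For a bounded function $f$ on $G$, set $\cK f(x):=-\beta\sum_yd(x,y)p(y)f(y)$. By \eqref{eq:triangle} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:smoothing}
\|\cK f\|_\infty\lesssim\beta\|vf\|_2\qquad\text{whenever }\sum_yp(y)f(y)=0.
\end{equation}
Define bounded functions $a_g$ by $gv=(1+a_g)v$. Lemma~\ref{lem:measure}(2) gives $1+a_g=\exp(-\frac\beta2(gU-U))$, and we also have $gp-p=(2a_g+a_g^2)p$. Hence
\begin{equation}\label{eq:EL}
\log(1+a_g)=\cK\left(a_g+\tfrac12a_g^2\right),\qquad\sum_yp(y)\left(a_g(y)+\tfrac12a_g(y)^2\right)=0.
\end{equation}

Let $\cL$ be the self-adjoint operator on $\ell^2(G)$ with kernel $\cL(x,y):=-\beta v(x)d(x,y)v(y)$, so that $\cL(vf)=v\cK f$. By Lemma~\ref{lem:measure}(3), its Hilbert--Schmidt norm is $O(\beta)$. It therefore has $O(\beta^2)$ eigenvalues exceeding $1/4$, counted with multiplicity, and we can choose $\theta\in[1/2,3/4]$ at distance $\Omega(\beta^{-2})$ from its spectrum. Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors with eigenvalue greater than $\theta$. Its rank $D$ is $O(\beta^2)$, possibly zero, and
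\begin{equation}\label{eq:coercive}
\|u\|_2\leq\|\Pi u\|_2+4\|(1-\cL)u\|_2\qquad\text{for all }u\in\ell^2(G).
\end{equation}
The rotation part of $g$ is
\[r(g):=\|(g-1)\Pi\|.\]
This is a pseudonorm, and taking adjoints shows that $\|\Pi(g-1)\|=r(g^{-1})=r(g)$.

Write $\cL_g:=g\cL g^{-1}$ and $\Pi_g:=g\Pi g^{-1}$. Since $d$ is left-invariant,
\begin{equation}\label{eq:kernel}
\cL_g(x,y)=(1+a_g(x))(1+a_g(y))\cL(x,y).
\end{equation}
Call $g$ \emph{small} if $t(g)\leq c_0\beta^{-2}$, where $c_0>0$ is a sufficiently small absolute constant. The implied constants below do not depend on $c_0$. If $g$ is a product of at most two small elements, then Lemma~\ref{lem:compare} and \eqref{eq:kernel} give
\begin{equation}\label{eq:first}
\|a_g\|_\infty\lesssim\beta t(g),\qquad\|\cL_g-\cL\|\lesssim\beta^2t(g).
\end{equation}

\subsection{Second differences}

Let $\varphi$ be a function on $[-\frac12,\frac12]$ or $[-\frac12,\frac12]^2$ whose first and second derivatives are $O(1)$. When $a$, $a'$, and $w$ are close enough to $0$, we have
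\begin{equation}\label{eq:taylor}
\varphi(a+a'+w)-\varphi(a)-\varphi(a')+\varphi(0)=\varphi'(0)w+O\big(|a||a'|+(|a|+|a'|+|w|)|w|\big).
\end{equation}
To see this, add and subtract $\varphi(a+a')$ and apply the mean value theorem.

\begin{lemma}\label{lem:second-v}
Let $g$ and $h$ be small, and let $w:=a_{hg}-a_g-a_h$, so that $vw=(h-1)(g-1)v$. Then
\[\|vw\|_2\leq2t(g)r(h)+O(\beta^3t(g)t(h)),\qquad\|w\|_\infty\lesssim\beta^4t(g)\big(r(h)+t(h)\big).\]
\end{lemma}
\begin{proof}
By \eqref{eq:first}, the functions $a_g$, $a_h$, and $w$ are all $O(c_0/\beta)$. Subtract the equations \eqref{eq:EL} for $g$ and for $h$ from those for $hg$, and apply \eqref{eq:taylor} to $\log(1+s)$ and to $s+s^2/2$. We obtain
\[w+e_1=\cK(w+e_2),\qquad\sum_yp(y)(w(y)+e_2(y))=0,\]
where the errors satisfy the pointwise bound
\[|e_1|+|e_2|\lesssim\beta^2t(g)t(h)+c_0\beta^{-1}|w|.\]
Multiplying by $v$ gives $(1-\cL)(vw)=\cL(ve_2)-ve_1$. Since $\|\cL\|\lesssim\beta$, it follows that
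\[\|(1-\cL)(vw)\|_2\lesssim\beta^3t(g)t(h)+c_0\|vw\|_2.\]
On the other hand, $\|\Pi(vw)\|_2\leq\|\Pi(h-1)\|\cdot\|(g-1)v\|_2=r(h)t(g)$. Insert both bounds into \eqref{eq:coercive}. For $c_0$ small, the term $O(c_0\|vw\|_2)$ can be absorbed into the left side, which gives the first claim.

For the second, \eqref{eq:smoothing} gives
\[\|w\|_\infty\lesssim\|e_1\|_\infty+\beta\|v(w+e_2)\|_2\lesssim c_0\|w\|_\infty+\beta^3t(g)t(h)+\beta\|vw\|_2.\]
Absorb the first term and apply the first claim.
\end{proof}

\begin{lemma}\label{lem:second-Pi}
If $g$ and $h$ are small, then
\[\|\Pi_g-\Pi\|\lesssim\beta^7t(g),\qquad\|\Pi_{hg}-\Pi_h-\Pi_g+\Pi\|\lesssim\beta^{12}t(g)\big(r(h)+t(h)\big).\]
\end{lemma}
\begin{proof}
Let $\gamma$ be the circle in the complex plane with diameter $[\theta,\|\cL\|+1]$. It has length $O(\beta)$ and lies at distance $\Omega(\beta^{-2})$ from the common spectrum of the self-adjoint operators $\cL_x$, for $x\in G$. For $z\in\gamma$, the resolvents $R_x:=(z-\cL_x)^{-1}$ thus satisfy
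\[\|R_x\|\lesssim\beta^2,\qquad R_x-R_y=R_x(\cL_x-\cL_y)R_y,\qquad\Pi_x=\frac1{2\pi i}\oint_\gamma R_x\,dz.\]
The first claim now follows from \eqref{eq:first}.

Put $\rho:=t(g)(r(h)+t(h))$ and $\Delta:=\cL_{hg}-\cL_h-\cL_g+\cL$. Apply \eqref{eq:taylor} to the function $(1+s)(1+s')$ in \eqref{eq:kernel}, and bound the operator norm by the Hilbert--Schmidt norm. With Lemma~\ref{lem:second-v}, this gives
\[\|\Delta\|\lesssim\beta\big(\|w\|_\infty+\beta^2t(g)t(h)\big)\lesssim\beta^5\rho.\]
The resolvent identity, applied to $R_{hg}-R_h$ and to $R_g-R_1$, yields
\[R_{hg}-R_h-R_g+R_1=R_{hg}\Delta R_h+(R_{hg}-R_g)(\cL_g-\cL)R_h+R_g(\cL_g-\cL)(R_h-R_1).\]
Since $\cL_{hg}-\cL_g=(\cL_h-\cL)+\Delta$, both $R_{hg}-R_g$ and $R_h-R_1$ have norm $O(\beta^4(\beta^2t(h)+\|\Delta\|))$. So, up to a constant factor, the right side has norm at most
\[\beta^4\|\Delta\|+\beta^8t(g)\big(\beta^2t(h)+\|\Delta\|\big)\lesssim\beta^{11}\rho,\]
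where we used $\beta^2t(g)\leq1$. Integrating over $\gamma$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:norm}}

Let $\Lambda:=C\beta^{12}$ for a large absolute constant $C$, and define the pseudonorms
\[\nu_0(g):=r(g)+\Lambda t(g),\qquad\nu(g):=24\nu_0(g).\]
If $t(g),t(h)\leq1/\Lambda$, then $g$ and $h$ are small. Lemmas~\ref{lem:compare}, \ref{lem:second-v}, and~\ref{lem:second-Pi} then give $\delta(g)\leq1/\beta$ and
\begin{align}
\Lambda\|(h-1)(g-1)v\|_2&\leq2\nu_0(g)\nu_0(h),\label{eq:A}\\
\|\Pi_g-\Pi\|&\leq\Lambda t(g),\label{eq:B}\\
\|\Pi_{hg}-\Pi_h-\Pi_g+\Pi\|&\leq\nu_0(g)\nu_0(h).\label{eq:C}
\end{align}
We also note that, since $g\Pi=\Pi_gg\Pi$,
\begin{equation}\label{eq:split}
g\Pi=\Pi g\Pi+(\Pi_g-\Pi)g\Pi.
\end{equation}

\medskip\noindent\textbf{Property (1).}
If $x\in B_1^n$, then $\delta(x)\leq n/\beta$, so $|x|\leq\lfloor4.2+n/\beta\rfloor\leq4+\lfloor10n/\beta\rfloor$ by Lemma~\ref{lem:compare}.

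\medskip\noindent\textbf{Property (2).}
Let $g,h\in B_1$ and $E:=\Pi_g-\Pi$. By \eqref{eq:split} and the identity $(h-1)E=(hEh^{-1}-E)h+E(h-1)$,
\[(h-1)(g-1)\Pi=(h-1)\Pi(g-1)\Pi+(hEh^{-1}-E)hg\Pi+E(h-1)g\Pi.\]
Let $X$ be the norm of the left side. Then $\|(h-1)g\Pi\|\leq X+r(h)$, and $hEh^{-1}-E$ is the operator in \eqref{eq:C}. Using \eqref{eq:B} and $\Lambda t(g)\leq1/2$, we get
\[X\leq r(h)r(g)+\nu_0(g)\nu_0(h)+\Lambda t(g)(X+r(h))\leq2\nu_0(g)\nu_0(h)+X/2.\]
Thus $X\leq4\nu_0(g)\nu_0(h)$. Now
\[[g,h]-1=g^{-1}h^{-1}\big((g-1)(h-1)-(h-1)(g-1)\big).\]
Applying the bound on $X$ and \eqref{eq:A} to both orderings of $g$ and $h$ gives $\nu_0([g,h])\leq12\nu_0(g)\nu_0(h)$, which is (2).

\medskip\noindent\textbf{Property (3).}
Let $\eta:=\eps/120$ and $S:=\{g:t(g)\leq\eta/\Lambda\}$. By Lemma~\ref{lem:cover}, $A$ is covered by $(\beta/\eps)^{O(\beta^2)}$ left translates of $S$. The operators $\Pi g\Pi$ lie in the unit ball of a normed space of real dimension $2D^2$, and this ball can be partitioned into at most $(5/\eta)^{2D^2}$ sets of diameter at most $\eta$. Partition $S$ accordingly. If $g$ and $g'$ lie in the same part, then \eqref{eq:B} and \eqref{eq:split} give
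\[r(g^{-1}g')=\|g'\Pi-g\Pi\|\leq3\eta,\]
while $\Lambda t(g^{-1}g')\leq2\eta$. So $\nu(g^{-1}g')\leq120\eta=\eps$, and each part lies in a left translate of $B_\eps$. Since $D\lesssim\beta^2$, the total number of translates is $\eps^{-O(\lambda^4)}$.\qed

\section{Solvable groups}\label{sec:solvable}

To prove Theorem~\ref{thm:solvable} we need a second argument for large $K$. Its first ingredient is a variant of \cite[Proposition~4.1]{Sanders}, in which the loss is $\exp(O(n^2\lambda^2))$.

\begin{lemma}\label{lem:root}
Let $A\subset G$ be finite and symmetric with $|A^3|\leq K|A|$, and let $n\geq2$. There is a centered set $S$ with
\[S^n\subset A^4,\qquad|S|\geq(n+\lambda)^{-O(\lambda^2)}|A|,\qquad|S^3|\leq e^{O(\lambda^2)}|S|.\]
\end{lemma}
\begin{proof}
Since $A$ need not contain the identity, we work with the centered set $\tilde A:=(A\times\{1\})\cup\{(1_G,0)\}$ in $G\times\ZZ/2\ZZ$. It satisfies $|\tilde A^3|\leq2K|\tilde A|$. Let $t$ be the pseudonorm on $\langle\tilde A\rangle$ from Section~\ref{sec:measure}, and put
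\[S_\eps:=\{g\in G:(g,0)\in\langle\tilde A\rangle,\ t((g,0))\leq\eps\}.\]
By Lemma~\ref{lem:compare}, there is an absolute constant $c\in(0,1/2]$ such that $S_c\times\{0\}\subset\tilde A^4$, and hence $S_c\subset A^4$. For $\eps\leq c$, Lemma~\ref{lem:cover} shows that some left translate of $\{t\leq\eps/2\}$ contains at least $(100\lambda/\eps)^{-O(\lambda^2)}|A|$ elements of $A\times\{1\}$. Multiplying on the left by the inverse of one of them gives the same lower bound for $|S_\eps|$.

Let $k:=\lceil\log(n+\lambda)\rceil$ and $\eps_j:=c3^{-j}/n$. Then $|S_{\eps_0}|\leq K^3|A|$ and $|S_{\eps_k}|\geq e^{-O(\lambda^2k)}|A|$. So $|S_{\eps_{j-1}}|\leq e^{O(\lambda^2)}|S_{\eps_j}|$ for some $1\leq j\leq k$, and we take $S:=S_{\eps_j}$.
\end{proof}

The second ingredient is the argument of \cite[Section~4]{Sch}, arranged so that the logarithm of the tripling constant appears only to the first power.

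\begin{lemma}\label{lem:solvable}
Let $S$ be a finite symmetric subset of a solvable group $G$, with $|S^3|\leq J|S|$. Suppose that commuting subsets of $S^2$ have size at most $M$, and that chains in $S^2$ have length less than $m$. Then $\log|S|\leq m(m+1)\log(J^{10}M)$.
\end{lemma}
\begin{proof}
For $Q\leq G$, write $\sigma(Q):=\log|S^2\cap Q|$. Let $g\in S^2\cap Q$, and let $N$ be a subgroup containing $[g,x]$ for all $x\in Q$. The map $x\mapsto[g,x]$ sends $S^2\cap Q$ into $S^8\cap N$, and each fiber $Y$ has $YY^{-1}\subset S^4\cap C_Q(g)$. By Lemma~\ref{lem:tripling},
\begin{equation}\label{eq:descent}
\sigma(Q)\leq\sigma(C_Q(g))+\sigma(N)+10\log J.
\end{equation}
Any centralizer descent using elements of $S^2$ can be continued until $S^2\cap Q_i\subset Z(Q_i)$. This takes fewer than $m$ steps, and at the end $\sigma(Q_i)\leq\log M$.

First, let $Q$ be any subgroup for which $S^2\cap[Q,Q]$ is commuting. Descend from $Q$ arbitrarily, using \eqref{eq:descent} with $N=[Q,Q]$ at each step. This gives $\sigma(Q)\leq m\log(J^{10}M)$.

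Now descend from $G$. At step $i$, let $N$ be the last term of the derived series of $Q_i$ with $S^2\cap N\not\subset Z(Q_i)$, and choose $g_{i+1}\in(S^2\cap N)\setminus Z(Q_i)$. Since $N\unlhd Q_i$, inequality \eqref{eq:descent} applies. The set $S^2\cap[N,N]$ is commuting, so $\sigma(N)\leq m\log(J^{10}M)$ by the previous paragraph. Summing \eqref{eq:descent} over the descent gives the required bound on $\sigma(G)\geq\log|S|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
We may assume $|A|\geq2$. Let $M\geq2$ be the largest size of a commuting subset of $A^4$. We must show that $\log|A|\lesssim\lambda^2\log^2M$.

If $\log M\geq\lambda$, this follows from Theorem~\ref{thm:main}. If $M^2\leq\lambda$, apply Lemma~\ref{lem:solvable} with $S=A$ and $m=M$; this is valid because a chain together with the identity is a commuting set. We get $\log|A|\lesssim\lambda^2$.

It remains to treat $\frac12\log\lambda<\log M<\lambda$. Let $m:=\lfloor\log_2M\rfloor+1$, and take $S$ from Lemma~\ref{lem:root} with $n=2m$. A chain of length $m$ in $S^2$ would give $2^m>M$ commuting elements of $S^{2m}\subset A^4$, so there is none. Lemmas~\ref{lem:root} and~\ref{lem:solvable} now give
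\[\log|A|\lesssim\lambda^2\log(2m+\lambda)+m^2(\lambda^2+\log M)\lesssim\lambda^2\log^2M.\qedhere\]
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Groups of slow growth}

We follow the deduction of Gromov's theorem in \cite{BGT}.

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Let $\kappa:=c\log^{1/4}n$. For large $n$, the radii $3^j\lceil\sqrt n\rceil$ with $0\leq j\leq\frac13\log n$ are at most $n$. By the pigeonhole principle, one of them, say $m$, satisfies $|S^{3m}|\leq e^{4\kappa}|S^m|$. By Theorem~\ref{thm:structure}, $S^m$ is covered by $\exp(O(\kappa^4+1))$ left cosets of a finite-by-nilpotent group $\Gamma$. If $c$ is small and $n_0$ is large, this number is less than $\sqrt n\leq m$. Hence $S^{j+1}\Gamma=S^j\Gamma$ for some $j<m$, which forces $G=S^j\Gamma$. So $\Gamma$ has finite index and is finitely generated, and it is virtually nilpotent by Lemma~\ref{lem:supplement}.
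\end{proof}

\subsection{Ramsey Cayley graphs and progression-free sets}

The deductions here are those of \cite[Sections~9 and~10]{Sch}, with Theorem~\ref{thm:main} as the new input.

\begin{lemma}\label{lem:piece}
Let $A\subset G$ be finite with $|AA^{-1}|\leq K|A|$. There are an abelian subgroup $V$, an element $g\in G$, and a nonempty set $A_0\subset gA\cap V$ such that $|A_0A_0^{-1}|\leq(2K)^{O(1)}|A_0|$ and $\log|A_0|\geq\Omega(\sqrt{\log|A|})-O(\lambda^2)$.
\end{lemma}
\begin{proof}
By \cite[Proposition~4.5]{Tao08}, there is a symmetric set $S$ with $|S|\geq|A|/(2K)$ and $|AS^nA^{-1}|\leq(2K)^{O(n)}|A|$ for all $n\geq1$. In particular, $|S^3|\leq(2K)^{O(1)}|S|$. Theorem~\ref{thm:main} gives an abelian subgroup $V$ such that $F:=S^2\cap V$ has $\log|F|\geq\Omega(\sqrt{\log|A|})-O(\lambda^2)$. We have $\sum_{g\in FA^{-1}}|gA\cap F|=|A||F|$ and $|FA^{-1}|\leq(2K)^{O(1)}|A|$. So some $A_0:=gA\cap F$ has size at least $(2K)^{-O(1)}|F|$. Finally, $|A_0A_0^{-1}|\leq|S^4\cap V|\leq(2K)^{O(1)}|F|$ by Lemma~\ref{lem:tripling}.
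\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
Let $|G|=N$ and $n:=\lceil24000\log N\rceil$. By \cite[Lemmas~10.4--10.6]{Sch}, it suffices to prove the following: if $A\subset G$ has $|A|=n$ and $|AA^{-1}|\leq40n\log n$, then $x,x^2,x^4,x^8\in AA^{-1}$ for some $x\neq1$ of order coprime to $6$.

Apply Lemma~\ref{lem:piece} with $K=40\log n$, so that $\log|A_0|\gtrsim\sqrt{\log\log N}$. Let $V_1\leq V$ consist of the elements of order coprime to $6$. Its index $m$ is at most $\exp(c\sqrt{\log\log N})$. Choose $A_1\subset A_0$ within one coset of $V_1$, with $|A_1|\geq|A_0|/m$. If $c$ is small and $N$ is large, then
\[|A_1A_1^{-1}|\leq(2K)^{O(1)}m|A_1|<|A_1|^{1+1/144}.\]
For a subset of an abelian group, this inequality implies that $y,y^2,y^4,y^8\in A_1A_1^{-1}$ for some $y\neq1$ \cite[Lemma~4.5]{CFPY}. Since $A_1A_1^{-1}\subset V_1\cap gAA^{-1}g^{-1}$, we may take $x=g^{-1}yg$.
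\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:roth}]
Apply Lemma~\ref{lem:piece} with $K=|AA^{-1}|/|A|$. The set $A_0$ lies in an abelian group and inherits the hypothesis on $A$. By \cite[Lemma~9.2]{Sch}, every such set satisfies $|A_0A_0^{-1}|\geq|A_0|\exp(\Omega(\log^{1/144}|A_0|))$. Hence $\log|A_0|\lesssim\lambda^{144}$, and so $\log|A|\lesssim\lambda^{288}$.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

Theorem~\ref{thm:main} has the optimal dependence on $|A|$, but we do not know the optimal dependence on $K$. The theorem says nothing once $\log2K$ is much larger than $\log^{1/4}|A|$.

\begin{question}\label{qn:poly}
Can the bound in Theorem~\ref{thm:main} be improved to $(2K)^{-C}\exp(c\sqrt{\log|A|})$?
\end{question}

A positive answer would give Conjecture~\ref{conj:sch} with $\alpha=1/2$ for all groups. By the argument of Section~\ref{sec:approach}, it would follow from Proposition~\ref{prop:norm} with $\lambda^2$ in place of $\lambda^4$. Our exponent $4$ comes only from the rotation part: the projection $\Pi$ has rank $D=O(\lambda^2)$, and we apply the pigeonhole principle to $D\times D$ matrices. The translation part costs just $\exp(O(\lambda^2\log(2+\lambda)))$.

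For Theorem~\ref{thm:structure}, the natural target is Eberhard's lower bound.

\begin{question}
Does Theorem~\ref{thm:structure} hold with $K^{O(\log\log K)}$ cosets for large $K$?
\end{question}

\end{document}
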